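\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\ii}{\mathsf{i}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\en}{\varepsilon}
\newcommand{\Op}{\boldsymbol{O}}
\newcommand{\pop}{\boldsymbol{p}}
\newcommand{\xop}{\boldsymbol{x}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator*{\Res}{Res}

\title{Exact spectral equations for the mirror curve of local $\bP^1\times\bP^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In connection with non-perturbative topological strings, we solve the spectral problem for the quantized mirror curve of local $\bP^1\times\bP^1$. For every real $\hbar>0$, every positive mass and every energy level, we prove the exact quantization condition conjectured by Wang, Zhang and Huang. For non-real $\hbar$, we extend the spectral equations of Kashaev and Sergeev to the case of double poles and show that they are necessary and sufficient. In the strong coupling regime their solutions give an orthogonal basis.
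\end{abstract}
\maketitle

\section{Introduction}

Quantization of the mirror curve of a toric Calabi--Yau threefold produces a functional difference operator \cite{ADKMV}, whose spectrum is expected to be governed by the enumerative geometry of the threefold \cite{GHM}. For local $\bP^1\times\bP^1$ the operator is
\begin{equation}\label{op}
\Op=\boldsymbol v+\boldsymbol v^{-1}+\boldsymbol u+m\boldsymbol u^{-1},\qquad \boldsymbol u\boldsymbol v=e^{\ii\hbar}\boldsymbol v\boldsymbol u .
\end{equation}
Its eigenvalue equation is also the Baxter equation of the two-particle relativistic Toda chain.

For real $\hbar$, the quantization condition of Nekrasov and Shatashvili \cite{NS} has poles at all rational values of $\hbar/2\pi$, see \cite{KM}. Wang, Zhang and Huang \cite{WZH} conjectured that the exact condition is obtained by adding the image of its instanton part under Faddeev's modular duality $\hbar\mapsto4\pi^2/\hbar$ \cite{F}. Hatsuda and Mari\~no \cite{HM} extended the conjecture to longer chains. The case $\hbar=2\pi$, $m=1$ is solved in \cite{KS}, see also \cite{MZ}. For rational $\hbar/2\pi$, Zakany \cite{Z} constructed eigenfunctions and quantization conditions from a resummed WKB Ansatz, and conjectural eigenfunctions for general $\hbar$ are given in \cite{FG}. To our knowledge, the conjecture has remained open for general real $\hbar$.

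For non-real $\hbar$ one can use convergent $q$-series. Following \cite{S}, Kashaev and Sergeev \cite{KS} treated $m=1$ in the strong coupling regime $|\hbar|=2\pi$. Their main theorem gives a sufficient condition for an Ansatz to be free of poles, provided that a certain Wronskian has simple zeros. Babelon, Kozlowski and Pasquier \cite{BKP} characterised the entire solutions of the Baxter equations for chains of any length and generic non-real $\hbar$. They left open the discreteness of the spectrum and the case of real $\hbar$.

In this paper we treat all $\hbar\in\C\setminus\R_{\le0}$. The main result, Theorem~\ref{main}, concerns arbitrary $\hbar>0$ and $m>0$. It states that the $n$-th eigenvalue of \eqref{op} corresponds, under the quantum mirror map, to the unique solution of
\[
\cN(\sigma)=n+1,\qquad n=0,1,2,\dots,
\]
where $\cN$ is the explicit function \eqref{N}, built from a convergent continued fraction and its modular dual. Theorem~\ref{thmNS} identifies this equation with the conjectured one. The series in the conjecture are summed by analytic continuation in $m$ when $\hbar/2\pi$ is Diophantine, and by continuity in $\hbar$ otherwise. For non-real $\hbar$, Theorem~\ref{thmC} turns the condition of \cite{KS} into a necessary and sufficient one, with a mass parameter and with no assumption on the Wronskian. Theorem~\ref{thmB} proves discreteness and completeness in the strong coupling regime. We do not prove the stronger conjecture of \cite{GHM} on the Fredholm determinant.

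The main idea for real $\hbar$ is to vary $m$ while keeping the Floquet exponent fixed. This variation turns out to be a gauge transformation holomorphic in a half-plane, so it transports the known eigenfunction at $m=0$ to any mass.

Section~\ref{s2} sets up the problem. Sections~\ref{s3}--\ref{s6} deal with real $\hbar$. There we study the functional equation (Sec.~\ref{s3}), construct the solution decaying at $+\infty$ (Sec.~\ref{s4}), prove the quantization condition (Sec.~\ref{s5}), and compare it with instanton counting (Sec.~\ref{s6}). Section~\ref{s7} deals with non-real $\hbar$.

\section{Background and statement of the problem}\label{s2}

Let $\xop$ and $\pop=(2\pi\ii)^{-1}\partial_x$ be the position and momentum operators in $L^2(\R)$. We write $\hbar=2\pi\bb^2$ with $\Re\bb>0$, and take $\boldsymbol u=e^{2\pi\bb\xop}$, $\boldsymbol v=e^{2\pi\bb\pop}$.

\medskip
\noindent\textbf{Conventions.} The mass is parametrised by $\zeta\in\R$. We always use the notation
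\begin{gather*}
q=e^{\pi\ii\bb^2},\quad \eta=\tfrac12(\bb+\bb^{-1}),\quad \mu=e^{2\pi\bb\zeta},\quad m=\mu^2,\\
u=e^{2\pi\bb x},\quad w=u/\mu,\quad s=e^{2\pi\bb\sigma}.
\end{gather*}
A tilde denotes the modular dual, obtained by replacing $\bb$ with $\bb^{-1}$ and the energy $\en$ with $\tilde\en$, at fixed $x,\zeta,\sigma$. Shifts, the reflection and the Wronskian are written as
\[
f^\pm(x)=f(x\pm\ii\bb),\qquad \check f(x)=f(2\zeta-x),\qquad [f,h]=fh^+-f^+h .
\]
The constant term of a Laurent series in $u$ or $w$ is denoted by $\langle\,\cdot\,\rangle$. The functions $e_\pm=e^{\pm\pi\ii x^2-2\pi\eta x}$ satisfy
\begin{equation}\label{epm}
e_\pm(x\mp\ii\bb)=-u\,e_\pm(x),\qquad e_\pm(x\pm\ii\bb)=-q^{\mp2}u^{-1}e_\pm(x),\qquad e_+e_-=\frac1{u\tilde u},
\end{equation}
together with the dual relations.

We need the double sine function $S(z|\omega_1,\omega_2)$ for $\Re\omega_j>0$ and $\omega_1\omega_2>0$. In our convention it is the reciprocal of the function $S_2$ of \cite{KLS}. It is symmetric in the periods and satisfies $S(z+\omega_1)=2\sin(\pi z/\omega_2)S(z)$. Its poles are $-j\omega_1-k\omega_2$ and its zeros are $(j+1)\omega_1+(k+1)\omega_2$, where $j,k\in\Z_{\ge0}$. In vertical strips,
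\begin{equation}\label{Sas}
|S(z)|\asymp\exp\Big(\frac{\pi|\Im z|}{\omega_1\omega_2}\Re\Big(z-\frac{\omega_1+\omega_2}2\Big)\Big),\qquad|\Im z|\to\infty .
\end{equation}
The periods are $\bb,\bb^{-1}$ unless indicated.

\subsection*{Statement of the problem}
The eigenvalue equations of $\Op$ and $\tilde\Op$ are
\begin{align}
\psi(x+\ii\bb)+\psi(x-\ii\bb)&=t\,\psi(x), & t&=\en-u-m/u,\label{E}\\
\psi(x+\ii/\bb)+\psi(x-\ii/\bb)&=\tilde t\,\psi(x), & \tilde t&=\tilde\en-\tilde u-\tilde m/\tilde u.\label{Ed}
\end{align}
Both are invariant under the reflection. Difference operators with step $\ii\bb$ and coefficients depending only on $u$ commute with all operators of the dual kind.

Let $\cD$ be the space of entire functions which decay faster than any exponential in every horizontal strip. It is invariant under the Fourier transformation. We call $\psi$ a \emph{weak solution} of \eqref{E} if $\int_\R\psi\,(\phi^++\phi^--t\phi)\,dx=0$ for all $\phi\in\cD$. An entire function is \emph{moderate} if it grows at most exponentially in every horizontal strip. By a shift of contour, moderate solutions are weak solutions.

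\begin{lemma}\label{weak}
Let $t$ be any Laurent polynomial in $u$. A weak solution $\psi$ with $e^{-C|x|}\psi\in L^2(\R)$ for some $C$ extends to a moderate entire solution.
\end{lemma}
\begin{proof}
By convolution with narrow Gaussians, we may use test functions which are holomorphic and superexponentially decaying only in some strip $|\Im x|<\Re\bb+\epsilon$. Put
\begin{equation}\label{phiz}
\phi_z(x)=\frac{e^{-(x-z)^2}}{2\pi\ii(x-z)},\qquad \mathcal C(z)=\int_\R\psi\phi_z\,dx .
\end{equation}
For $|\Im z|>\Re\bb$, testing with $\phi_z$ gives $\mathcal C^++\mathcal C^-=t\,\mathcal C+H$, where
\[
H(z)=\int_\R\psi(x)\big(t(x)-t(z)\big)\phi_z(x)\,dx
\]
is moderate. This recursion continues $\mathcal C$ from each half-plane to a moderate entire function. The difference of the two continuations solves the homogeneous equation, and it equals $\psi$ on $\R$ by Plemelj's formula.
\end{proof}

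For non-real $\hbar$, the problem is to find the \emph{joint eigenfunctions}, that is, the non-zero $\psi\in L^2(\R)$ solving \eqref{E} and \eqref{Ed} weakly. The separate terms of the equations need not be square integrable.

For $\bb>0$, as in \cite{LST}, $\Op$ denotes the self-adjoint operator of the closed form
\[
\int2\cosh(2\pi\bb p)|\hat\psi(p)|^2dp+\int(u+m/u)|\psi(x)|^2dx .
\]
The approximation $e^{-\epsilon\xop^2}e^{-\epsilon\pop^2}\psi\to\psi$ shows that $\cD$ is a form core. By Rellich's criterion the spectrum is discrete,
\[
2+2\mu<\en_0\le\en_1\le\cdots .
\]
Each $\en_n$ is continuous in $(\bb,\zeta)$. Indeed, upper semicontinuity follows from the min-max principle with trial functions in $\cD$, and lower semicontinuity from Rellich's criterion and Fatou's lemma.

\section{The main functional equation for real $\hbar$}\label{s3}

In Sections~\ref{s3}--\ref{s6} we assume $\bb>0$, so that $|q|=1$.

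\subsection{The continued fraction and the quantum mirror map}
Let $\Re\en>0$ and $|\en|>2+2\mu$. The \emph{central annulus}
\[
|u|+m/|u|<|\en|-2
\]
contains the circle $|w|=1$. On it the function $t(w)=\en-\mu(w+w^{-1})$ satisfies $|t|>2$. Define
\begin{equation}\label{R}
R(w)=t(w)-\cfrac1{t(q^2w)-\cfrac1{t(q^4w)-\cdots}}\ .
\end{equation}
If all entries satisfy $|t|\ge2+\epsilon$, the convergents obey $|R_n|\ge1+\epsilon$ and $|R_{n+1}-R_n|\le(1+\epsilon)^{-2n}$. Hence $R$ is holomorphic, $|R|>1$ and $|R-\en|<|\en|$. The function $\check R(w)=R(1/w)$ is the same fraction with $q$ inverted, and
\[
R+1/R^+=t=\check R+1/\check R^- .
\]
We introduce the Laurent expansions
\begin{equation}\label{lg}
\log R=\sum_{k\in\Z}\ell_kw^k,\qquad g:=\frac1{\check R-1/R^+}=\frac1{R-1/\check R^-}=\sum_{k\in\Z}g_kw^k ,
\end{equation}
where $\log R=\log\en+\log(R/\en)$ with principal branches. Note that $\check g=g$. For real $\en$ we have $R>1$ and $g>0$ on $|w|=1$.

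\begin{lemma}\label{smooth}
The coefficients $\ell_k,g_k$ are smooth in $(\bb,\mu,\en)$ and holomorphic in $\mu,\en$, including at $\mu=0$. They and each of their derivatives decay exponentially in $|k|$, locally uniformly in the parameters. If $q^{2k}=1$, then
\begin{equation}\label{var}
\partial_\en\ell_k=g_k,\qquad\partial_\mu\ell_k=-g_{k-1}-g_{k+1}.
\end{equation}
\end{lemma}
\begin{proof}
The exponential bound for $R_{n+1}-R_n$ persists for complex $\bb$ within distance $c/n$ of the real axis. By Cauchy's estimates, all derivatives of $R_n$ converge locally uniformly. This proves the first two assertions.

Let $\partial$ be $\partial_\en$ or $\partial_\mu$, and put $L=\partial\log R$, so that $RL-L^+/R^+=\partial t$. By \eqref{lg}, both $g/R^+$ and $(gR)^+-1$ equal $1/(R^+\check R-1)$. Therefore
\[
g\,\partial t=gRL-(gRL)^++L^+,
\]
and we take the coefficient of $w^k$.
\end{proof}

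The \emph{quantum mirror map} \cite{ACDKV} is
\begin{equation}\label{mirror}
\sigma=\ell_0/(2\pi\bb).
\end{equation}
Since $g_0>0$, it maps the half-line $\en>2+2\mu$ increasingly onto an open half-line in $\R_{>0}$. We write $\en(\sigma)$ for its inverse. At $\mu=0$ we have $\en=s+s^{-1}$. At fixed $\sigma$, formula \eqref{var} gives $|\partial\en/\partial\mu|<2$, so $\en-2\mu$ increases as $\mu$ decreases. Thus $\en(\sigma)$ can be followed down to $\mu=0$, and
\begin{equation}\label{near}
|\en(\sigma)-s-s^{-1}|\le2\mu .
\end{equation}

\begin{definition}
A number $\sigma>0$ is \emph{admissible} for $(\bb,\zeta)$ if both $\en(\sigma)>2+2\mu$ and $\tilde\en(\sigma)>2+2\tilde\mu$ are defined.
\end{definition}

Admissibility is an open condition, and it is preserved when $\zeta$ decreases. By the implicit function theorem and compactness of $[0,\mu]$, the functions $\en(\sigma)$ and $\tilde\en(\sigma)$ extend holomorphically to a disc around any admissible point. One disc serves for all nearby $(\bb,\zeta)$ and all smaller masses, including zero. We take it so small that
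\[
\Re\sigma>0,\quad|\Im\sigma|<\tfrac14\min(\bb,\bb^{-1}),\quad\Re\en>0,\quad|\en|>2+2\mu,\quad g_0\ne0,
\]
and the dual conditions hold there. Its points will be called \emph{nearly admissible}.

\subsection{Cancellation of small denominators}
We call $\bb^2$ \emph{Diophantine} if $|q^{2k}-1|\ge c|k|^{-C}$ for some $c,C>0$ and all $k\ne0$. This holds for almost all $\bb$ and is invariant under $\bb\mapsto\bb^{-1}$. For such $\bb$, with $\en=\en(\sigma)$ and $\tilde\en=\tilde\en(\sigma)$, put
\begin{equation}\label{nu}
a_k=\frac{k\,g_k\ell_k}{g_0},\qquad\nu=\sum_{k\ne0}\frac{a_k}{q^{-2k}-1},\qquad\Omega(\sigma,\zeta)=4\ii\,(\bb\nu+\bb^{-1}\tilde\nu).
\end{equation}
The coefficients $a_k$ make sense for all $\bb>0$. The next lemma is an analytic form of the pole cancellation known for formal series \cite{KM,HM}. It uses Chambers' formula \cite{C}, whose role in modular duality was found in \cite{HKT}.

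\begin{lemma}\label{cancel}
The function $\Omega$ extends to all $\bb>0$ as a continuous function of $(\sigma,\zeta,\bb)$, holomorphic in nearly admissible $\sigma$. It decays exponentially as $\zeta\to-\infty$, locally uniformly in $(\sigma,\bb)$.
\end{lemma}
\begin{proof}
Put $\Delta_{kl}=k\bb-l/\bb$. We first show that
\begin{equation}\label{res}
a_k=\tilde a_l\quad\text{whenever }\Delta_{kl}=0 .
\end{equation}
By analyticity we may take $\sigma$ real. Let $\bb^2=M/N$ in lowest terms. The product $V=\prod_{j=0}^{N-1}R(q^{2j}w)$ is an eigenvalue of the ordered product of the matrices $\left(\begin{smallmatrix}t(q^{2j}w)&-1\\1&0\end{smallmatrix}\right)$. The trace of this product is a Laurent polynomial of degree $N$, invariant under $w\mapsto q^2w$. Hence
\[
V+V^{-1}=c-\mu^N(w^N+w^{-N}),\qquad\log V=N\sum_j\ell_{Nj}w^{Nj},
\]
with a real constant $c$, and $V>1$ on $|w|=1$.

Now $\mu^N=\tilde\mu^M$ and $w^N=\tilde w^M$. The mean of $\log V$ over the unit circle is strictly increasing in $c$. It equals $2\pi N\bb\sigma=2\pi M\sigma/\bb$, which is also the mean of $\log\tilde V$. Thus $c=\tilde c$ and $V=\tilde V$, so $k\ell_k=l\tilde\ell_l$ for $(k,l)=(Nj,Mj)$. By \eqref{var},
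\[
\frac{g_k}{g_0}=\frac{\partial_\sigma\ell_k}{2\pi\bb}=\frac{\bb\,\partial_\sigma\tilde\ell_l}{2\pi}=\frac{\tilde g_l}{\tilde g_0}.
\]
This proves \eqref{res}.

The function
\[
\kappa(z,\bb)=\frac{\bb}{e^{-2\pi\ii z}-1}+\sum_{l\in\Z}\frac{\bb\,e^{-(z-l)^2/\bb^2}}{2\pi\ii(z-l)}
\]
is entire and $1$-periodic in $z$. For Diophantine $\bb^2$ we can rewrite \eqref{nu} as
\begin{equation}\label{reg}
\frac\Omega{4\ii}=\sum_ka_k\kappa(k\bb^2,\bb)+\sum_l\tilde a_l\kappa(l\bb^{-2},\bb^{-1})-\sum_{(k,l)\ne(0,0)}\frac{a_k-\tilde a_l}{2\pi\ii\Delta_{kl}}\,e^{-\Delta_{kl}^2}.
\end{equation}
By \eqref{res}, every term extends continuously to all $\bb>0$. Since $a_k$ vanishes at $\mu=0$, Lemma~\ref{smooth} gives
\[
|a_k|+|\partial_\bb a_k|\le Ce^{c\zeta-c|k|}
\]
for some $c>0$, for $\zeta$ bounded above and locally uniformly in $(\sigma,\bb)$. The same holds for $\tilde a_l$.

Fix a compact interval of values of $\bb$. If $\Delta_{kl}$ vanishes in a slightly larger interval, then $|k|\asymp|l|$, and the mean value theorem bounds the $(k,l)$ term. Otherwise $|\Delta_{kl}|\ge c(|k|+|l|)$. In both cases the term is $O(e^{c\zeta-c|k|-c|l|})$, with a smaller $c$. Thus \eqref{reg} converges locally uniformly and gives the extension.
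\end{proof}

For all $\bb>0$ and nearly admissible $\sigma$ we can now define
\begin{equation}\label{N}
\cN(\sigma)=\delta(\sigma)-4\sigma\zeta+\int_{-\infty}^\zeta\Omega(\sigma,\zeta')\,d\zeta',\qquad\delta(\sigma)=\frac1{\pi\ii}\log\frac{S(\bb+2\ii\sigma)}{S(\bb-2\ii\sigma)},
\end{equation}
where $\delta(0)=0$. This function is continuous in $(\sigma,\zeta,\bb)$ and holomorphic in $\sigma$.

\subsection{Floquet solutions}
Until the end of Section~\ref{s4}, $\bb^2$ is Diophantine. Put
\begin{equation}\label{P}
P=\exp\sum_{k\ne0}\frac{\ell_kw^k}{q^{-2k}-1},\qquad\gamma=\frac12\int_0^m\nu\,\frac{dm}m,
\end{equation}
where the integral is taken at fixed $\sigma$. Define
\[
f_1=e^{\gamma+2\pi\ii\sigma x}P,\qquad f_2=e^{-\gamma-2\pi\ii\sigma x}\check P .
\]
Then $f_1^-=Rf_1$ and $f_2^+=\check Rf_2$, so both functions solve \eqref{E} in the vertical strip over the central annulus. Their Wronskian
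\begin{equation}\label{W12}
[f_1,f_2]=P\check P/g
\end{equation}
is a function of $u$ invariant under $u\mapsto q^2u$, hence a non-zero constant.

As functions of $u$, the fractions $R,\check R$ are holomorphic in $m$ down to $m=0$. The same follows for $\en,P,\check P$ and
\begin{equation}\label{nu2}
\nu=\langle g\,u\partial_u\log P\rangle/\langle g\rangle .
\end{equation}
At $m=0$ the functions $g,P,\check P$ are holomorphic at $u=0$, with $P(0)=\check P(0)=1$. In particular $\nu=0$ there, and $\gamma$ is holomorphic in $m$.

When $\en$ and $\tilde\en$ have the same exponent $\sigma$, the functions
\[
\Psi_1=e^{\gamma+\tilde\gamma+2\pi\ii\sigma x}P\tilde P,\qquad\Psi_2=e^{-\gamma-\tilde\gamma-2\pi\ii\sigma x}\check P\check{\tilde P}
\]
solve both \eqref{E} and \eqref{Ed}.

\begin{lemma}\label{central}
Let $\sigma$ and $\sigma'$ be the exponents assigned to $\en$ and $\tilde\en$ by \eqref{mirror} and its dual, both with positive real part. Let $\psi$ be a holomorphic solution of \eqref{E} and \eqref{Ed} in a vertical strip lying over both central annuli. If $\Re\sigma\ne\Re\sigma'$, then $\psi=0$. If $\sigma=\sigma'$, then $\psi$ is a linear combination of $\Psi_1$ and $\Psi_2$.
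\end{lemma}
\begin{proof}
The projection $\psi\mapsto f_1[\psi,f_2]/[f_1,f_2]$ is a difference operator with coefficients depending only on $u$. It therefore commutes with the dual equation and with the dual projection. So we may assume that $\psi/f_i$ is $\ii\bb$-periodic and $\psi/\tilde f_j$ is $\ii/\bb$-periodic, for some $i,j\in\{1,2\}$.

Divide $\psi/f_i$ by $\tilde P$ if $j=1$, and by $\check{\tilde P}$ if $j=2$. The result is a Laurent series in $\tilde u$. Under $\tilde u\mapsto\tilde q^2\tilde u$ it is multiplied by $e^{\pm2\pi(\sigma-\sigma')/\bb}$ if $i=j$, and by $e^{\pm2\pi(\sigma+\sigma')/\bb}$ if $i\ne j$. Both assertions follow, because $|\tilde q|=1$ and $\tilde q$ is not a root of unity.
\end{proof}

\subsection{Variation of the mass}
\begin{lemma}\label{gauge}
Fix a nearly admissible $\sigma$. Suppose that the circle $|u|=r$ lies in the central annulus for all $m\in[m_0,m_1]$, where $m_0\ge0$. Then there are functions $A(u),B(u)$, holomorphic near $\{|u|\ge r\}\cup\{\infty\}$ and with $B(\infty)=0$, such that the operator
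\[
\boldsymbol G\psi=A\psi+B\psi^+
\]
maps solutions of \eqref{E} at $m_0$ to solutions at $m_1$, and maps $f_j|_{m_0}$ to $f_j|_{m_1}$ for $j=1,2$.
\end{lemma}
\begin{proof}
Let a dot denote $\partial_m$ at fixed $x$ and $\sigma$. Define $\alpha,\beta$ by
\[
\dot f_j=\alpha f_j+\beta f_j^+,\qquad j=1,2 .
\]
By Cramer's rule these are holomorphic functions of $u$ near the circle, and $\beta=-g\,\partial_m\log(f_1/f_2)$. We have $m\partial_m|_u=m\partial_m|_w-\frac12w\partial_w$. With $K=w\partial_w\log P$, this gives
\[
m\partial_m\log(f_1/f_2)=\nu-\tfrac12(K+\check K)+m\partial_m|_w\log(P/\check P).
\]
The last term is odd under $w\mapsto1/w$, while $g$ is even. Hence \eqref{nu2} implies
\begin{equation}\label{beta0}
\langle\beta\rangle=0 ,
\end{equation}
which holds at $m=0$ by continuity.

For any solution $f$ and any functions $\alpha,\beta$, the function $h=\alpha f+\beta f^+$ satisfies $h^++h^--th=L_1f^++L_2f$, where
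\[
L_1(\alpha,\beta)=\alpha^+-\alpha^-+(t\beta)^+-t\beta,\qquad L_2(\alpha,\beta)=\beta^--\beta^++t(\alpha^--\alpha).
\]
In our case $L_1=0$ and $L_2=\dot t=\dot\en-1/u$.

Let $\alpha_>,\beta_>$ be the parts of $\alpha,\beta$ with strictly positive powers of $u$. On this pair, $L_1$ has only positive powers and $L_2$ only non-negative powers. On the complementary pair, by \eqref{beta0}, $L_1$ has only negative powers and $L_2$ only non-positive powers. Consequently
\[
L_1(\alpha_>,\beta_>)=0,\qquad L_2(\alpha_>,\beta_>)=c
\]
for a constant $c$. The functions $h_j=\alpha_>f_j+\beta_>f_j^+$ then satisfy
\[
[f_i,h_j]-[f_i,h_j]^-=c\,f_if_j .
\]
For $i\ne j$ these are functions of $u$. Taking constant terms and using \eqref{W12} and $g_0\ne0$, we get $c=0$.

Now $[f_j,h_j]$ is $\ii\bb$-periodic and equals $e^{\pm4\pi\ii\sigma x}$ times a Laurent series in $u$. It vanishes since $|s|\ne1$. So $h_j/f_j$ is a function of $u$ invariant under $u\mapsto q^2u$, hence a constant $c_j$. This gives $\beta_>=(c_2-c_1)g$. Taking constant terms once more, we obtain $\beta_>=0$, and then $\alpha_>=0$.

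We have shown that the matrix $\boldsymbol F$ with columns $(f_j,f_j^+)^T$ satisfies
\[
\dot{\boldsymbol F}=\begin{pmatrix}\alpha&\beta\\-\beta^+&\alpha^++(t\beta)^+\end{pmatrix}\boldsymbol F,
\]
with a coefficient matrix that is holomorphic near $\{|u|\ge r\}\cup\{\infty\}$ and diagonal at $\infty$. The propagator of this linear equation from $m_0$ to $m_1$ has the same properties. Let $(A,B)$ be its first row. Then $\boldsymbol G$ maps $f_j|_{m_0}$ to $f_j|_{m_1}$. That it maps all solutions to solutions amounts to two identities for $A$ and $B$. They hold near the circle, and hence everywhere by analytic continuation.
\end{proof}

\section{Behaviour at infinity and the eigenfunction}\label{s4}

We say that $\psi$ is \emph{regular at $+\infty$} if, for large $\Re x$,
\[
\psi=e_+F_+(1/u,1/\tilde u)+e_-F_-(1/u,1/\tilde u)
\]
with $F_\pm$ holomorphic near $(0,0)$. By \eqref{epm}, this property is preserved by $\boldsymbol G$ and $\tilde{\boldsymbol G}$. It is also preserved by the difference operators $\Op$ and $\tilde\Op$, because the terms of order $u$, respectively $\tilde u$, cancel.

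\begin{lemma}\label{infty}
Let $m\ge0$ and $\en\in\C$. A moderate solution of \eqref{E} with $\int_0^\infty u|\psi|^2dx<\infty$ is regular at $+\infty$. The Wronskian of two solutions regular at $+\infty$ is a function of $\tilde u$ which is holomorphic and vanishes at $\tilde u=\infty$.
\end{lemma}
\begin{proof}
For large $|u|$ the fractions $R$ and $\check R$ converge again, and they equal $-u+O(1)$. Applying the construction \eqref{P} to $\log(-R/u)$ and $\log(-\check R/u)$, we get solutions $E_\pm$ such that $E_\pm/e_\pm$ is holomorphic in $1/u$ with value $1$ at $u=\infty$. Their Wronskian is $-1/\tilde u$.

Write $\psi=A_+E_++A_-E_-$ with $\ii\bb$-periodic coefficients. These are exponentially bounded, hence meromorphic at $\tilde u=\infty$. If the larger of their pole orders were $k\ge1$, we would have, on the real axis,
\[
u|\psi|^2=\tilde u^{2k-1}\big|c_+e^{\pi\ii x^2}+c_-e^{-\pi\ii x^2}+o(1)\big|^2,\qquad(c_+,c_-)\ne(0,0),
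\]
which is not integrable. So $A_\pm$ are holomorphic at $\infty$. The same argument applies to any solution regular at $+\infty$, and both assertions follow.
\end{proof}

\begin{lemma}\label{half}
Let $\sigma$ be nearly admissible. There is a solution $\psi_\sigma$ of \eqref{E} and \eqref{Ed}, holomorphic in a half-plane $\Re x>\zeta-\epsilon$ and regular at $+\infty$, such that near the line $\Re x=\zeta$
\begin{equation}\label{psis}
\psi_\sigma=\Psi_1-e^{\pi\ii\delta(\sigma)}\Psi_2=\Psi_1-e^{\pi\ii\cN(\sigma)}\check\Psi_1 .
\end{equation}
\end{lemma}
\begin{proof}
At zero mass we use the eigenfunction known from \cite{K,KLS,FT}:
\[
\psi^0(x)=\int_{\R+\ii c}e^{2\pi\ii px}\Phi(p)\,dp,\qquad\Phi(p)=S(-\ii p+\ii\sigma)S(-\ii p-\ii\sigma),
\]
where $|\Im\sigma|<c<\eta$. By \eqref{Sas} the integral converges, and $\psi^0=O(e^{-2\pi cx})$ on $\R$. The function $\Phi$ has no poles above the contour, and
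\[
\Phi(p+\ii\bb)=\big(s+s^{-1}-2\cosh2\pi\bb p\big)\Phi(p).
\]
Together with the dual relation, this shows that $\psi^0$ solves \eqref{E} and \eqref{Ed} weakly at $m=\tilde m=0$. We may take $c>\bb/2$, so by Lemmas~\ref{weak} and~\ref{infty} the function $\psi^0$ is entire and regular at $+\infty$.

In a left half-plane, $\psi^0$ is a combination of $\Psi_1,\Psi_2$ by Lemma~\ref{central}. We find the coefficients by moving the contour below the poles $p=\pm\sigma$ and letting $x\to-\infty$. They are a non-zero multiple of $(S(-2\ii\sigma),S(2\ii\sigma))$. Since $S(2\ii\sigma)/S(-2\ii\sigma)=-e^{\pi\ii\delta}$, we can normalise $\psi^0=\Psi_1-e^{\pi\ii\delta}\Psi_2$.

By compactness, there are $-\infty=\zeta_0<\zeta_1<\dots<\zeta_J=\zeta$ such that the line $\Re x=\zeta_j$ lies over both central annuli for all mass parameters in $[\zeta_{j-1},\zeta_j]$. Let $\boldsymbol G_j$ and $\tilde{\boldsymbol G}_j$ be the operators of Lemma~\ref{gauge} for this line and this interval. Each commutes with all difference operators of the other kind. Hence $\boldsymbol G_j\tilde{\boldsymbol G}_j$ maps joint solutions to joint solutions, and maps $\Psi_i|_{\zeta_{j-1}}$ to $\Psi_i|_{\zeta_j}$. The function
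\[
\psi_\sigma=\boldsymbol G_J\tilde{\boldsymbol G}_J\cdots\boldsymbol G_1\tilde{\boldsymbol G}_1\psi^0
\]
is therefore regular at $+\infty$ and satisfies the first equality in \eqref{psis}. The second follows from
\[
\check\Psi_1=e^{2\gamma+2\tilde\gamma+4\pi\ii\sigma\zeta}\Psi_2,\qquad\int_{-\infty}^\zeta\Omega\,d\zeta'=\frac{2\ii}\pi(\gamma+\tilde\gamma).\qedhere
\]
\end{proof}

\begin{lemma}\label{dio}
The operators $\Op$ and $\tilde\Op$ have simple spectra and the same eigenfunctions. These are the functions $\psi_\sigma$ with $\sigma$ admissible and $\cN(\sigma)\in\Z$. Every nearly admissible solution of $\cN(\sigma)\in\Z$ is admissible.
\end{lemma}
\begin{proof}
Let $\mathcal S$ be the space of entire functions $\psi$ such that $\psi$ and $\check\psi$ are regular at $+\infty$. Its elements are $O(e^{-2\pi(\eta-|\Im x|)|\Re x|})$ in horizontal strips. Since $\eta>\bb^{\pm1}/2$, they belong to both form domains. The difference operators preserve $\mathcal S$, and testing against the form core $\cD$ shows that they agree on $\mathcal S$ with the self-adjoint operators.

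If $\cN(\sigma)\in\Z$, then $\check\psi_\sigma=-e^{\pi\ii\cN}\psi_\sigma$ by \eqref{psis}. So $\psi_\sigma$ extends to an element of $\mathcal S$ and is an eigenfunction of both operators. Then $\en>2+2\mu$ and $\tilde\en>2+2\tilde\mu$, so $\sigma$ is admissible.

Conversely, by Lemmas~\ref{weak} and~\ref{infty}, each eigenspace of $\Op$ lies in $\mathcal S$. It is therefore invariant under $\tilde\Op$ and spanned by joint eigenfunctions. Let $\psi$ be one of them. By Lemma~\ref{central}, its two eigenvalues have the same exponent $\sigma$, which is thus admissible, and $\psi$ is a combination of $\Psi_1,\Psi_2$.

Suppose that $\psi$ is not proportional to $\psi_\sigma$. Then $[\psi,\psi_\sigma]$ is a non-zero multiple of $[\Psi_1,\Psi_2]$, and hence of $\tilde g$, by \eqref{W12} and its dual. But this Wronskian is holomorphic for $|\tilde w|\ge1$ and vanishes at $\infty$, so its constant term is zero. This contradicts $\tilde g_0>0$. The eigenspace is thus spanned by $\psi_\sigma$. Consequently $\check\psi_\sigma=\pm\psi_\sigma$, which means $\cN(\sigma)\in\Z$. The same argument applies to $\tilde\Op$.
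\end{proof}

\section{The quantization condition}\label{s5}

\begin{theorem}\label{main}
Let $\bb>0$ and $m>0$ be arbitrary. For each $n\in\Z_{\ge0}$, the equation
\begin{equation}\label{QC}
\cN(\sigma)=n+1
\end{equation}
has exactly one admissible solution $\sigma_n$, and $\cN$ takes no other integer values at admissible points. The spectra of $\Op$ and $\tilde\Op$ are simple, and their eigenvalues in increasing order are
\[
\en_n=\en(\sigma_n),\qquad\tilde\en_n=\tilde\en(\sigma_n).
\]
If $\bb^2$ is Diophantine, the common eigenfunction is $\psi_{\sigma_n}$, and it has parity $(-1)^n$.
\end{theorem}
\begin{proof}
Define $\sigma_n$ as the image of $\en_n$ under \eqref{mirror}. It is continuous in $(\bb,\zeta)$. For Diophantine $\bb^2$, Lemma~\ref{dio} and the monotonicity of the mirror maps show that $\sigma_n$ is also the image of $\tilde\en_n$ under the dual map. By continuity this holds for all $\bb$, so $\sigma_n$ is always admissible. The function $\cN(\sigma_n)$ is continuous in $(\bb,\zeta)\in\R_{>0}\times\R$ and takes integer values on a dense set. It is therefore a constant $j_n\in\Z$.

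To compute $j_n$, fix a Diophantine $\bb^2$ and let $\zeta\to-\infty$. Take $\sigma=y/(4|\zeta|)$ with $y$ in a compact subset of $\R_{>0}$, and put $d=s+s^{-1}-2\asymp\zeta^{-2}$. By \eqref{near}, $\sigma$ is admissible for large $|\zeta|$. For $0<\mu'\le\mu$ we have $|t|\ge2+d/2$ on the circles $|w|^{\pm1}=d/(4\mu')$. There $|g|\le2/d$ and $\log R$ is bounded, while $g_0$ is bounded below. Cauchy's estimates give
\[
|a_k|\le C|k|\,d^{-1}(4\mu'/d)^{2|k|},
\]
and likewise for $\tilde a_k$. So the integral in \eqref{N} is $O(\zeta^6(m+\tilde m))$, and
\begin{equation}\label{lim}
\cN\big(y/(4|\zeta|)\big)\to y
\end{equation}
locally uniformly in $y>0$. By the intermediate value theorem and Lemma~\ref{dio}, there is an eigenvalue with $y$ close to any given positive integer. Hence $\limsup4|\zeta|\sigma_n\le n+1$.

For the opposite bound, use $\Op-2\ge(2\pi\bb\pop)^2+u+m/u$ and substitute $x=\zeta+|\zeta|X$:
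\[
(\zeta/\bb)^2(\Op-2)\ge-\partial_X^2+(\zeta/\bb)^2\,\mathbf 1_{|X|\ge1}.
\]
The $n$-th level of this square well tends to the Dirichlet value $\pi^2(n+1)^2/4$. By \eqref{near}, this gives $\liminf4|\zeta|\sigma_n\ge n+1$. Thus $4|\zeta|\sigma_n\to n+1$, and \eqref{lim} yields $j_n=n+1$. In particular, the $\sigma_n$ are distinct for all $(\bb,\zeta)$.

Finally, let $\bb$ be arbitrary, and suppose that $\cN(\sigma)=j\in\Z$ at an admissible point. The function $\cN$ is analytic and non-constant on the admissible half-line. Take $\bb_i\to\bb$ with $\bb_i^2$ Diophantine. By Hurwitz's theorem, the equation $\cN=j$ at $\bb_i$ has nearly admissible solutions tending to $\sigma$. By Lemma~\ref{dio} and what we have just proved, $j\ge1$ and these solutions equal $\sigma_{j-1}(\bb_i)$. Hence $\sigma=\sigma_{j-1}(\bb)$.
\end{proof}

\section{Comparison with the Nekrasov--Shatashvili free energy}\label{s6}

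Let $\bb^2$ be Diophantine and $s>1$, and put $q_1=q^{-2}$, $q_2=e^h$. For a pair of partitions $\lambda=(\lambda^+,\lambda^-)$, the box $(i,j)$ of $\lambda^\pm$ has content $c=s^{\pm1}q_1^{i-1}q_2^{j-1}$. Let $K=\sum c$ and $K^*=\sum c^{-1}$, with sums over all boxes. The tangent character
\[
(s+s^{-1})(K^*+q_1q_2K)-(1-q_1)(1-q_2)KK^*
\]
is a sum of $4|\lambda|$ monomials $\omega\ne1$. Nekrasov's partition function of the pure five-dimensional $SU(2)$ theory is the formal series
\[
Z=\sum_\lambda m^{|\lambda|}Z_\lambda,\qquad Z_\lambda=(q_1q_2)^{|\lambda|}\prod_\omega(1-\omega)^{-1}.
\]
We use the identity underlying Nekrasov's $qq$-characters \cite{N}. Put
\[
Y_\lambda(z)=(z+z^{-1}-s-s^{-1})\prod_{c}\frac{(z-q_1c)(z-q_2c)}{(z-c)(z-q_1q_2c)} .
\]
For generic $h$, the poles of $1/Y_\lambda(z)$ and of $Y_\lambda(q_1q_2z)$ in $\C^*$ are simple. They lie at the contents of the addable and of the removable boxes, respectively. If $\lambda'$ is obtained from $\lambda$ by adding a box of content $c$, the change in the tangent character gives
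\begin{equation}\label{qq}
Z_{\lambda'}\Res_{z=c}Y_{\lambda'}(q_1q_2z)=-Z_\lambda\Res_{z=c}\frac1{Y_\lambda(z)} .
\end{equation}

The next statement is a relation of Matone type \cite{M}. Its proof makes the limit shape argument of \cite{NPS} precise, order by order in $m$. For related recent work on quantum periods and the Nekrasov--Shatashvili limit, see \cite{CGG,GZ}.

\begin{theorem}\label{thmNS}
The limit $F=\lim_{h\to0}h\log Z$ exists coefficientwise in $m$, and $s\partial_sF$ is the Taylor series of $-4\gamma$ at $m=0$.
\end{theorem}
\begin{proof}
All expressions below are formal series in $m$ or $\mu$, and $\en=\en(\sigma)=s+s^{-1}+O(m)$. At each order only finitely many of the points $s^{\pm1}q_1^j$ occur. Let $\rho_j^\pm(f)$ be the integral of $f\,dz/(2\pi\ii z)$ over a small circle around $s^{\pm1}q_1^j$.

\emph{Step 1.} Put $T(z)=z+z^{-1}-\en$, and define series with rational coefficients by
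\[
Y(z)+\frac m{Y(z/q_1)}=T(z),\qquad U(z)=Y\Big(\frac1{q_1z}\Big),\qquad\Gamma(z)=\frac1{Y(z)+Y(1/z)-T(z)} .
\]
At $z=sq_1^j$, the series $Y$ is regular and invertible if $j<0$, and so is $U$ if $j\ge0$. The recursion gives $\Gamma(z)=U/(YU-m)$ and $\Gamma(q_1z)=Y/(YU-m)$, where $Y,U$ are taken at $z$. Therefore
\begin{equation}\label{Gam}
\frac{\Gamma(q_1z)}{\Gamma(z)}=\frac YU,\qquad\Gamma(q_1z)=\frac1U+\frac{m\Gamma(z)}{U^2},\qquad\Gamma(z)=\frac1Y+\frac{m\Gamma(q_1z)}{Y^2}.
\end{equation}

Write $P=\sum P_jw^j$. Equation \eqref{E} for $f_1$ reads
\[
T(sq_1^j)P_j+\mu(P_{j-1}+P_{j+1})=0 .
\]
The equations with $j\ne0$ determine all $P_j\in\C[[\mu]]$ from $P_0=1+O(\mu)$. Hence $P_{j+1}=-\mu P_j/U(sq_1^j)$ for $j\ge0$, and $P_j=-\mu P_{j+1}/Y(sq_1^j)$ for $j<0$. The equation with $j=0$ then says that $1/\Gamma$ vanishes at $z=s$, and this zero is simple. By \eqref{Gam}, $\rho_j^+(\Gamma)$ is proportional to $P_j^2$. Using \eqref{W12} and \eqref{nu2}, we obtain
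\begin{equation}\label{nu3}
\nu=\frac{\sum_jjP_j^2}{\sum_jP_j^2}=\frac{\sum_jj\rho_j^+(\Gamma)}{\sum_j\rho_j^+(\Gamma)} .
\end{equation}
Moreover,
\[
\prod_{j=0}^{k-1}Y(q_1^jz)=\frac{\Gamma(q_1^kz)}{\Gamma(z)}\prod_{j=0}^{k-1}U(q_1^jz).
\]
Modulo $m^k$, the right side is $z-s$ times a series regular and invertible at $s$. The same is true of $\prod_{j<k}Y_\emptyset(q_1^jz)$. As $k$ is arbitrary,
\begin{equation}\label{con}
\sum_j\rho_j^+\log(Y/Y_\emptyset)=0 .
\end{equation}

\emph{Step 2.} Put $\mathcal M=\sum_{\pm,j}j\rho_j^\pm\log(Y/Y_\emptyset)$. We show that $s\partial_s\mathcal M=-2\nu$. Let $L=\partial_\en\log Y$ and $\Theta=(\Gamma Y-1)L$. Differentiating the recursion for $Y$ and multiplying by $\Gamma$ gives
\[
L(z)=-\Gamma(z)+\Theta(z/q_1)-\Theta(z).
\]
Since $\Theta$ vanishes at $0$ and $\infty$, we have $\sum_{\pm,j}\rho_j^\pm(\Theta)=0$. Since $\Gamma(1/z)=\Gamma(z)$, we have $\rho^-_{-j}(\Gamma)=-\rho_j^+(\Gamma)$. Also
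\[
s\partial_s\log(Y/Y_\emptyset)=(s\partial_s\en)L+(s-s^{-1})/Y_\emptyset .
\]
Differentiating \eqref{con} and $\mathcal M$, we thus find
\[
(s\partial_s\en)\sum_j\rho_j^+(\Gamma)=1,\qquad s\partial_s\mathcal M=-2(s\partial_s\en)\sum_jj\rho_j^+(\Gamma),
\]
and the claim follows from \eqref{nu3}.

\emph{Step 3.} It remains to prove that $h\,m\partial_m\log Z\to\mathcal M$. Let $\E$ be the average with weights $m^{|\lambda|}Z_\lambda/Z$, so that $m\partial_m\log Z=\E|\lambda|$. A box with content near $s^{\pm1}q_1^j$ contributes $-h$ to $\rho_j^\pm\log(Y_\lambda/Y_\emptyset)$ and $h$ to $\rho_{j+1}^\pm\log(Y_\lambda/Y_\emptyset)$. Hence
\begin{equation}\label{conl}
\sum_j\rho_j^+\log(Y_\lambda/Y_\emptyset)=0,\qquad\sum_{\pm,j}j\rho_j^\pm\log(Y_\lambda/Y_\emptyset)=h|\lambda| .
\end{equation}
Put $d=Y_\lambda-Y$. We have $d=O(h)+O(m)$, and each $Z_\lambda$ has a pole of finite order at $h=0$. So at a given order in $m$, power series in $d$ may be truncated under $\E$ with an error $o(1)$. By \eqref{conl}, it suffices to prove that
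\begin{equation}\label{fact}
\E[d(z_1)\cdots d(z_r)]\to0\qquad(h\to0,\ r\ge1),
\end{equation}
coefficientwise, and locally uniformly away from the points $s^{\pm1}q_1^j$ that occur.

Assume \eqref{fact} modulo $m^k$, and work modulo $m^{k+1}$. For large $r$ the claim follows from the estimate just made, so we use descending induction on $r$. Put $D=d(z_2)\cdots d(z_r)$ and $\Phi(z)=\E[d(z)D]$. For $\varphi$ holomorphic in a small disc around $s^{\pm1}q_1^j$, summation of \eqref{qq} gives
\[
\oint\varphi(z)\,\E[D\,Y_\lambda(q_1q_2z)]\,dz=-m\oint\varphi(z)\,\E[D_z/Y_\lambda(z)]\,dz .
\]
Here $D_z$ is obtained from $D$ by multiplying each $Y_\lambda(z_i)$ by the factor $1+O(h)$ of a box with content $z$.

Because of the factor $m$, the hypothesis modulo $m^k$ applies to the right side. It therefore equals
\[
-m\,\E[D]\oint\frac{\varphi\,dz}{Y(z)}+o(1)=\E[D]\oint\varphi\,Y(q_1q_2z)\,dz+o(1).
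\]
Thus $\oint\varphi(z)\Phi(q_1q_2z)\,dz\to0$. The coefficients of $\Phi$ are rational and finite at $0$ and $\infty$, so Cauchy's formula gives $\Phi(z)=\Phi(\infty)+o(1)$.

Finally, \eqref{con} and \eqref{conl} give $\sum_j\rho_j^+\log(1+d/Y)=0$. We multiply by $D$, average, and use the claim for larger $r$. This yields $\sum_j\rho_j^+(\Phi/Y)=o(1)$. Since $\sum_j\rho_j^+(1/Y)=(s-s^{-1})^{-1}+O(m)$ is invertible, $\Phi(\infty)=o(1)$. This proves \eqref{fact}.
\end{proof}

The standard integral representation of the double sine function gives
\[
\delta(\sigma)=\frac1{2\pi}\int_{\R+\ii0}\Big(1-\coth\frac{\bb\tau}2\coth\frac\tau{2\bb}\Big)\frac{\sin2\sigma\tau}\tau\,d\tau .
\]
Evaluating this integral by residues and using Theorem~\ref{thmNS}, we bring \eqref{QC} to the form
\begin{multline}\label{WZHeq}
4\sigma(\sigma-\zeta)-\frac{\bb^2+\bb^{-2}}6+\sum_{k\ge1}\frac{s^{-2k}\cot(\pi k\bb^2)+\tilde s^{-2k}\cot(\pi k\bb^{-2})}{\pi k}\\
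+\frac{s\partial_sF+\tilde s\partial_{\tilde s}\tilde F}{2\pi\ii}=n+\frac12 .
\end{multline}
This is the condition conjectured in \cite{WZH,HM}, with K\"ahler parameters $4\pi\bb\sigma$ and $4\pi\bb(\sigma-\zeta)$. The series $s\partial_sF$ converges for small mass and continues analytically along $[0,m]$. By Lemma~\ref{cancel}, the whole left side extends continuously to all $\bb>0$.

\begin{remark}
The fraction $R/\en$ is holomorphic in $(1/\en,\mu/\en)$ near the origin. For Diophantine $\bb^2$ it follows that $\gamma$ is holomorphic in $(1/s,\mu/s)$ near the origin. So the large radius expansion of \eqref{WZHeq} converges at $\sigma_n$ for all but finitely many $n$.
\end{remark}

\begin{remark}
As a check, at $\bb=m=1$ the first terms of $\cN$ are
\[
4\sigma^2+\tfrac16-2\pi^{-2}(1+4\pi\sigma)e^{-4\pi\sigma}.
\]
The value $\log\en_0=2.881815\ldots$ from \cite{KS} corresponds to $\sigma=0.45764\ldots$, where these terms add up to about $1.0001$.
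\end{remark}

\section{The case of non-real $\hbar$}\label{s7}

Exchanging $\Op$ and $\tilde\Op$ if necessary, we assume $\Im\bb^2>0$, so that $|q|<1<|\tilde q|$. We also assume $\zeta\ge0$. This is no restriction, since a Fourier transformation combined with translations turns $\Op,\tilde\Op$ at $\zeta$ into $\mu\Op,\tilde\mu\tilde\Op$ at $-\zeta$. We write $y=x-\zeta$, $\Lambda=\ii\bb\Z+\ii\bb^{-1}\Z$, and $[\,\cdot\,,\cdot\,]^\sim$ for the dual Wronskian.

\subsection{The spectral equations}
As in \cite{KS}, let $\chi$ be the power series solution of
\begin{equation}\label{chi}
\chi(z/q^2)+q^2z^2\chi(q^2z)=(1-\en z+mz^2)\chi(z),\qquad\chi(0)=1 .
\end{equation}
Its coefficients obey $(q^{-2n}-1)c_n=-\en c_{n-1}+(m-q^{2n-2})c_{n-2}$, so $\chi$ is entire. Comparing lowest order terms shows that every solution meromorphic at $0$ is a multiple of $\chi$. Let $\tilde\chi$ be the same function for the parameters $(\tilde q^{-1},\tilde m,\tilde\en)$.

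By \eqref{epm}, the functions
\[
Q=e_-\chi(1/u),\qquad\tilde Q=e_+\tilde\chi(1/\tilde u)
\]
solve \eqref{E} and \eqref{Ed}, respectively. The Wronskians $W=[\check Q,Q]$ and $\tilde W=[\check{\tilde Q},\tilde Q]^\sim$ are invariant under the reflection, and
\begin{equation}\label{Wq}
\begin{aligned}
W(x+\ii\bb)&=W(x),&W(x+\ii/\bb)&=\tilde q^2\tilde w^2W(x),\\
\tilde W(x+\ii/\bb)&=\tilde W(x),&\tilde W(x+\ii\bb)&=q^{-2}w^{-2}\tilde W(x).
\end{aligned}
\end{equation}
If $W$ vanished identically, then $\chi(z/q^2)/\chi(z)$ would tend to $q^2/m$ as $z\to\infty$. As $|q^2/m|<1$, this would force $\chi=0$ by Liouville's theorem. So $W$ is a theta function of order two.

In this section $\sigma$ denotes a zero of $W$. The zeros modulo $\Lambda$ are then $\sigma$ and $2\zeta-\sigma$. Their multiplicity $k$ is $2$ if $2(\sigma-\zeta)\in\Lambda$, and $1$ otherwise. We choose the representative $\sigma$ so that $Q(\sigma)\tilde Q(\sigma)\ne0$. This is possible because lattice shifts can make both $|u|$ and $|\tilde u|$ large. Put
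\[
G=w\,\frac{\chi(u/m)}{\chi(1/u)},\qquad\tilde G=\tilde w\,\frac{\tilde\chi(\tilde u/\tilde m)}{\tilde\chi(1/\tilde u)},\qquad A=\frac{\tilde\chi(1/\tilde u)}{\tilde u},
\]
and, for $\xi=\pm1$,
\begin{equation}\label{ans}
\psi^\xi=\frac{A\check Q+\xi\check AQ}W=\frac{\tilde wAQ}W\big(e^{4\pi\ii\zeta y}G+\xi\tilde G\big).
\end{equation}
For $m=1$ this is the Ansatz of \cite{KS}, where the case $k=2$ is excluded.

\begin{theorem}\label{thmC}
A pair $(\en,\tilde\en)\in\C^2$ admits a joint eigenfunction if and only if, for some $\xi=\pm1$, both functions
\begin{equation}\label{SE}
\tilde W\qquad\text{and}\qquad e^{4\pi\ii\zeta y}G+\xi\tilde G
\end{equation}
vanish at $x=\sigma$ to order at least $k$. The joint eigenspace is then one-dimensional and spanned by $\psi^\xi$.
\end{theorem}
\begin{proof}
Joint eigenspaces are invariant under the reflection. Let $\psi$ be a joint eigenfunction with $\check\psi=\xi\psi$. It is moderate by Lemma~\ref{weak}, so $[\psi,Q]$ is a function of $\tilde u$ meromorphic at $\infty$. Since $Q/e_-$ and $Q^+/e_-$ depend only on $u$, the function
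\[
[\psi,Q]/(ue_-)=e_+\tilde u\,[\psi,Q]
\]
solves \eqref{Ed}. By the uniqueness of $\tilde\chi$, we get $[\psi,Q]=cA$ for a constant $c$. Reflection gives $[\psi,\check Q]=-\xi c\check A$. Hence $\psi=c\psi^\xi$ by Cramer's rule.

Next we determine when $\psi^\xi$ is entire. It is a meromorphic solution of \eqref{E} of parity $\xi$. We can also write it as
\[
\psi^\xi=\check B\tilde Q+\xi B\check{\tilde Q},\qquad B=C\,\frac{\chi(1/u)}u\,\frac{e^{-2\pi\ii y^2}}W,
\]
with a constant $C\ne0$. By \eqref{Wq}, $B$ is $\ii/\bb$-periodic. So $\psi^\xi$ also solves \eqref{Ed}, and
\begin{equation}\label{two}
[\psi^\xi,Q]=\frac{\tilde\chi(1/\tilde u)}{\tilde u},\qquad[\psi^\xi,\tilde Q]^\sim=\xi C\,\frac{\chi(1/u)}u\,\mathcal E,\qquad\mathcal E=e^{-2\pi\ii y^2}\frac{\tilde W}W .
\end{equation}
The function $\mathcal E$ is elliptic by \eqref{Wq}.

By parity and the two difference equations, $\psi^\xi$ is entire as soon as it is holomorphic at the four points $\sigma$, $\sigma+\ii/\bb$, $\sigma+\ii\bb$, $\sigma+\ii/\bb+\ii\bb$. Since $Q$ does not vanish at the first two, the first identity in \eqref{two} reduces the last two points to the first two. By \eqref{ans}, holomorphy at $\sigma$ is the condition on the second function in \eqref{SE}. Given this, the second identity in \eqref{two} shows that holomorphy at $\sigma+\ii/\bb$ is the condition on $\tilde W$.

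Suppose that both conditions hold. Then $\mathcal E$ is constant. Put $r=|\psi^\xi|/(|e_+|+|e_-|)$, and fix a horizontal strip of width greater than $2\Re\eta$. Solve the first identity in \eqref{two} for $\psi^\xi(x-\ii\bb)$ and the second for $\psi^\xi(x+\ii/\bb)$, in terms of $\psi^\xi(x)$. By \eqref{epm}, for large $\Re x$ in the strip,
\[
r(x')\le(1+C'e^{-c\Re x})\,r(x)+C',\qquad x'\in\{x-\ii\bb,\ x+\ii/\bb\},
\]
with constants $c,C'>0$. Both steps move to the right, one downwards and the other upwards. So every point far to the right in the strip is reached from a fixed compact set in $O(\Re x)$ steps inside the strip. Hence $r=O(\Re x)$. By parity, $\psi^\xi$ is moderate and square integrable, so it is a joint eigenfunction.

Finally, if both signs $\xi$ occurred, we would have $\check Q(\sigma)=0$. Then $W(\sigma)=0$ would give $\check Q(\sigma+\ii\bb)=0$. So $\check Q$ would vanish on $\sigma+\ii\bb\Z$, contrary to $\chi(0)=1$.
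\end{proof}

\subsection{Completeness in the strong coupling regime}
\begin{theorem}\label{thmB}
Let $\bb=e^{\ii\theta}$ with $0<\theta<\pi/2$. The closure of $\Op|_\cD$ is a normal operator with compact inverse and simple spectrum. Its adjoint is the closure of $\tilde\Op|_\cD$. Every solution of the spectral equations of Theorem~\ref{thmC} has $\tilde\en=\bar\en$, and the corresponding functions $\psi^\xi$ form an orthogonal basis of $L^2(\R)$.
\end{theorem}
\begin{proof}
Here $\eta=\Re\bb^{\pm1}=\cos\theta$. We adapt the factorisation found in \cite{KMZ} for real $\hbar$. The unitary operator $e^{\pi\ii\pop^2}$ preserves $\cD$ and conjugates $\Op$ to
\[
\Op'\phi=(1+u/q)\phi^-+\big(1+m/(qu)\big)\phi^+ .
\]
Put $H(x)=S(\frac32\bb+\frac12\bb^{-1}-\ii x\,|\,2\bb,\bb^{-1})$, so that $H^+/H^-=2\cosh\pi\bb(x+\ii\bb/2)$. Define
\[
k_2=e^{\pi\ii y^2/2}H(x-2\zeta)H(-x),\qquad k_1=(1+u/q)/k_2^- .
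\]
Then $k_1k_2^+=1+m/(qu)$, that is,
\[
\Op'\phi=k_1\big((k_2\phi)^++(k_2\phi)^-\big).
\]

In a strip slightly wider than $|\Im x|\le\eta$, the function $k_2$ is holomorphic and has just two simple zeros, $x_1=-\ii\eta$ and $x_2=2\zeta+\ii\eta$. The only real zero of $1+u/q$ is $x_1+\ii\bb$, and it cancels in $k_1$. By \eqref{Sas},
\[
|k_1|\asymp|k_2|\asymp e^{\pi\eta|x|/2}\quad\text{on }\R .
\]
Thus $k_2^{-1}(2\cosh2\pi\bb\pop)^{-1}k_1^{-1}$ is a Hilbert--Schmidt left inverse of $\Op'|_\cD$.

We show that $\Op'\cD$ is dense. Let $\psi\in L^2(\R)$ satisfy $\int\psi\,\Op'\phi\,dx=0$ for all $\phi\in\cD$, and put $f=k_1\psi$. Take test functions as in the proof of Lemma~\ref{weak}. Those vanishing at $x_1$ and $x_2$ are divisible by $k_2$. Therefore
\[
\int f\,(\phi^++\phi^-)\,dx=c_1\phi(x_1)+c_2\phi(x_2)
\]
for some constants $c_1,c_2$. Let $\phi=\phi_z$ from \eqref{phiz}, with $z=x_2+\ii\epsilon$ and $\epsilon\downarrow0$. The left side is $O(\epsilon^{-1/2})$ by the Cauchy--Schwarz inequality, while $|\phi_z(x_2)|\asymp\epsilon^{-1}$. So $c_2=0$, and similarly $c_1=0$.

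By Lemma~\ref{weak} with $t=0$, the function $f$ is moderate and $2\ii\bb$-antiperiodic. It is thus a Laurent polynomial in $e^{\pi x/(2\bb)}$ with only odd powers. Since $|e^{\pi x/(2\bb)}|=e^{\pi\eta x/2}$, the condition $f/k_1\in L^2(\R)$ forces $f=0$.

The closure of $\Op$ is therefore bijective with compact inverse. By complex conjugation, so is the closure of $\tilde\Op$. The latter is contained in the injective operator $\Op^*$, so the two coincide. Since $\Op$ and $\tilde\Op$ commute on $\cD$, we have $\|\Op\phi\|=\|\tilde\Op\phi\|$ there. Hence the closure of $\Op$ is normal and has an orthogonal basis of eigenvectors. These are exactly the joint eigenfunctions, and they have $\tilde\en=\bar\en$. Theorem~\ref{thmC} gives the remaining assertions.
\end{proof}

\end{document}
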